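\documentclass{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\varepsilon}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\tc}{\mathtt{c}}
\newcommand{\td}{\mathtt{d}}

\title[Sobolev instability for the generalized KdV equation]
{Sobolev instability and norm inflation in the generalized KdV equation on the circle}
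\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every integer $p\geq4$, the periodic generalized KdV equation
$u_t+u_{xxx}\pm(u^p)_x=0$ has smooth solutions which start arbitrarily small in $H^s$
and later become arbitrarily large in $H^s$. For even $p$ this holds for all $s>0$,
$s\neq1$, and for odd $p$ it holds for $s\geq 2p+12$. Terms of higher degree may be added
to the nonlinearity. If $p$ is even and $0<s<1/(p-1)$, the growth occurs in arbitrarily
short time. In particular the quartic KdV equation is ill-posed in $H^s(\T)$ for
$0<s<1/3$, well above its scaling exponent $-1/6$.
\end{abstract}

\tableofcontents

\section{Introduction}

We study transfers of energy between Fourier modes for small real solutions of the
generalized Korteweg--de Vries equation
\begin{equation}\label{gKdV}
\partial_tu+\partial_x^3u+\partial_x f(u)=0,\qquad x\in\T=\R/2\pi\Z,
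\end{equation}
where $f$ is a real polynomial of the form
\begin{equation}\label{f}
f(u)=\kappa u^p+O(u^{p+1}),\qquad \kappa=\pm1,\qquad p\geq4.
\end{equation}
The mean, the $L^2$ norm and the energy are conserved, so a solution which is small in
$H^1$ stays small in $H^1$. For KdV and modified KdV, that is $f=\pm u^2$ and $f=\pm u^3$,
the conservation laws of \cite{MGK} give the same conclusion in every $H^s$, $s\in\N$. No
such laws are known for $p\geq4$, and it is natural to ask whether the conclusion survives.

This is the KdV version of the problem of growth of Sobolev norms, to which Bourgain
\cite{B00} drew attention for Hamiltonian PDEs on compact domains. The model result is due to
Colliander, Keel, Staffilani, Takaoka and Tao.

\begin{theorem}[\cite{CKSTT}]\label{thm:CKSTT}
Given $s>1$ and $\mu,\cK>0$, the defocusing cubic NLS on $\T^2$ has a smooth solution with
$\|u(0)\|_{H^s}\leq\mu$ and $\|u(T)\|_{H^s}\geq\cK$ for some $T>0$.
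\end{theorem}

Estimates of $T$ were obtained by Guardia--Kaloshin \cite{GK}. The theorem was extended to
other powers \cite{HP,GHP}, to convolution potentials \cite{Gua}, to irrational tori
\cite{GG,Giu} and to quasilinear Schr\"odinger equations on $\T^2$ \cite{CGIS}. Very recently
Chen \cite{Chen} constructed unbounded orbits of the cubic NLS on the square torus. In one space
dimension, Maspero--Murgante \cite{MM} and Langella--Maspero--Murgante--Terracina \cite{LMMT}
proved analogues of Theorem \ref{thm:CKSTT} for a fractional quasilinear NLS and for water waves
with constant vorticity. Their mechanism needs a dispersion of order less than one, so that a
transport term governs the high frequencies.

For \eqref{gKdV} the known results go in the opposite direction. Staffilani \cite{St} proved
polynomial upper bounds for the $H^s$ norms of solutions bounded in $H^1$, and Oh--Stefanov
\cite{OS} improved them to $t^{s-1+}$. Bernier--Gr\'ebert \cite{BG} proved that typical small
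solutions are stable for very long times, under a nondegeneracy condition on the low order terms
of $f$. To our knowledge, no analogue of Theorem \ref{thm:CKSTT} was known for any $f$ or any $s$.

\smallskip

The construction of \cite{CKSTT} rests on a finite set $\Lambda$ made of resonant rectangles,
and on a \emph{toy model} in which all the modes of one generation take the same value. It meets
several obstacles here. The dispersion $j^3$ has no nontrivial resonances of three or four waves.
The first ones involve five, for instance
\[
7+8=1+5+9,\qquad 7^3+8^3=1^3+5^3+9^3 .
\]
Next, the strength of an interaction depends on the frequencies involved, so that distinct modes
do not obey the same equation. Finally, the nonlinearity loses a derivative.

We start from the idea used by Giuliani--Guardia \cite{GG} and Giuliani \cite{Giu} on irrational
tori. The unstable orbit is found for an ideal system which is not contained in the equation.
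Diophantine approximation gives a set of modes on which the equation is close to that system, and
a large dilation of the set makes the other errors negligible. Only finitely many terms need to be
normalized.

In \cite{GG,Giu} it is the resonance relations that hold approximately. Here they hold exactly,
and we approximate a \emph{symmetry}. Our ideal configuration has irrational frequencies, many of
which coincide. For even $p$ the coincidences make the toy model monotone, and its cascade orbits
are found without any shadowing argument. We then split the repeated frequencies into distinct
rational ones, keeping the prescribed resonances and creating no others. Rational points on
elliptic curves take the place of the convergents of \cite{GG,Giu}.

\subsection{Main results}
For $u=\sum_{j\in\Z}u_je^{\ii jx}$ we set
\[
\|u\|_s^2=\sum_{j\in\Z}\langle j\rangle^{2s}|u_j|^2,\qquad \langle j\rangle=\max\{1,|j|\}.
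\]
\noindent\textbf{Notation.} We write $X\lesssim Y$ or $X=O(Y)$ for $|X|\leq CY$. The dependence of
$C$ is specified in each section.

\smallskip

The first result covers even $p$, in particular the quartic KdV equation.

\begin{theorem}\label{thm:even}
Let $f$ be as in \eqref{f} with $p$ even, and let $s>0$, $s\neq1$. For all $\mu,\cK>0$ there are a
time $T>0$ and a global smooth real solution $u$ of \eqref{gKdV}, with zero mean, such that
\begin{equation}\label{growth}
\|u(0)\|_s\leq\mu,\qquad \|u(T)\|_s\geq\cK,\qquad \sup_{t\in\R}\|u(t)\|_{L^\infty}\leq\mu .
\end{equation}
Moreover:
\begin{itemize}
\item[(i)] if $s>1$, one can require $\sup_{t\in\R}\|u(t)\|_1\leq\mu$;
\item[(ii)] if $s<1/(p-1)$, one can require $T\leq\mu$.
\end{itemize}
\end{theorem}

\begin{remark}
The conservation laws exclude $s=0$ and $s=1$. So the theorem holds for every $s\geq0$ for which
it can hold.
\end{remark}

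\begin{remark}
Item (ii) is a norm inflation result: for no positive time does the flow on smooth data extend to
a map into $C([0,T];H^s)$ which is continuous at $0\in H^s(\T)$. Equation \eqref{gKdV} is locally
well-posed for $s\geq1/2$, and below $1/2$ the solution map was known not to be analytic
\cite{CKSTT04}. The scaling exponent is $\frac12-\frac{2}{p-1}$. Hence (ii) gives ill-posedness at
subcritical regularity for $p=4$, $0<s<1/3$, and for $p=6$, $1/10<s<1/5$. In contrast, the quartic
equation on $\R$ is well-posed for $s>-1/6$ \cite{Gr}, and KdV is well-posed in $L^2(\T)$
\cite{B93}.
\end{remark}

For odd $p$ the resonant Hamiltonian also contains terms which depend only on the actions. They
destroy the monotonicity, and we need a different toy model.

\begin{theorem}\label{thm:odd}
Let $f$ be as in \eqref{f} with $p$ odd, and let $s\geq2p+12$. Then \eqref{growth} and item
\textup{(i)} of Theorem \ref{thm:even} hold.
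\end{theorem}

\begin{remark}
Both signs are allowed, so the defocusing quintic equation is included. The two theorems show that,
for $f=\pm u^p$ with $p\geq2$, the origin is Lyapunov stable in every $H^s$, $s\in\N$, if and only
if $p\leq3$.
\end{remark}

\begin{remark}
We do not construct a single orbit which is unbounded in $H^s$, and we do not estimate $T$ in terms
of $\cK/\mu$ outside the range of (ii). The case of odd $p$ and $1<s<2p+12$ is left open.
\end{remark}

\subsection{Plan of the paper}
Section \ref{sec:proof} begins with the dilation and the resonant system. Section \ref{sec:Lambda}
contains the arithmetic construction of $\Lambda$. In Section \ref{sec:NF} we compute the resonant
system on $\Lambda$ and remove the nonresonant terms. The cascade for even $p$ is constructed in
Section \ref{sec:toy}. Section \ref{sec:approx} compares resonant orbits with true solutions, and
Section \ref{sec:growth} completes the proof of Theorem \ref{thm:even}. Theorem \ref{thm:odd}
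requires only a new toy model, which is given in Section \ref{sec:odd}.

\section{Proof of main results}\label{sec:proof}

Throughout, $n=p+1$ and $r=p-1\geq3$. We use the following consequence of the local theory in
$H^s(\T)$, $s\geq1/2$, and of persistence of regularity \cite{CKSTT04} (see also \cite{St}): for a
real polynomial $f$ and smooth real data, \eqref{gKdV} has a unique smooth solution, which exists as
long as its $H^1$ norm stays bounded.

Let $q\in\N$ and $0<A\leq1$. The function $u(t,x)=A\,v(q^3t,qx)$ solves \eqref{gKdV} if $v$ is
$2\pi$-periodic and
\begin{equation}\label{scaled}
\partial_tv+\partial_x^3v+\e\,\partial_xF(v)=0,\qquad \e=A^{p-1}q^{-2},\qquad F(v)=A^{-p}f(Av).
\end{equation}
The coefficients of the polynomial $F(v)-\kappa v^p$ are $O(A)$. If $v$ has zero mean, then
\begin{equation}\label{normscale}
\|u(t)\|_s=Aq^s\|v(q^3t)\|_s .
\end{equation}
The resonant system of \eqref{scaled}, in the slow time $\tau=p!\,\e t$, is
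\begin{equation}\label{res}
\dot w_j=-\frac{\ii\kappa j}{p!}\sum_{\substack{j_1+\dots+j_p=j\\ j_1^3+\dots+j_p^3=j^3}}
w_{j_1}\cdots w_{j_p},\qquad w_{-j}=\overline{w_j},\qquad w_0=0 .
\end{equation}
For $j>0$ it reads $\dot w_j=-\ii\kappa j\,\partial\cH/\partial\overline{w_j}$, where
\begin{equation}\label{Hres}
\cH=\frac1{n!}\sum_{\substack{j_1+\dots+j_n=0\\ j_1^3+\dots+j_n^3=0}}w_{j_1}\cdots w_{j_n}.
\end{equation}
Complex conjugation changes the sign of $\kappa$ in \eqref{res}. We therefore take $\kappa=1$ when
we construct orbits of this system.

\subsection{The set $\Lambda$}\label{sec:Lambda}
For $a,b>0$ let $\cC_{a,b}$ be the real curve
\[
\cC_{a,b}=\{(c,d,e)\in\R^3:\ c+d+e=a+b,\quad c^3+d^3+e^3=a^3+b^3\}.
\]

\begin{lemma}\label{lem:curve}
The curve $\cC_{a,b}$ is the real affine part of a smooth plane cubic. There is a locally finite set
$\cE\subset(0,\infty)$ such that, if $a,b$ are positive rational numbers and $a/b\notin\cE$, then
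every nonempty open subset of $\cC_{a,b}$ contains infinitely many rational points.
\end{lemma}

\begin{proof}
Put $x=d+e$, $y=c+e$, $z=c+d$. The equations become $x+y+z=2(a+b)$ and $xyz=ab(a+b)$. The projective
closure is
\[
E:\quad (x+y+z)^3=\nu\,xyz,\qquad \nu=\frac{8(a+b)^2}{ab}\geq32 .
\]
Such a cubic is singular only for $\nu=0$ or $27$. Thus $E$ is an elliptic curve with origin
$O=[1:-1:0]$, and it depends analytically on $t=a/b$. It contains the point $P_t=[b:a:a+b]$. The
exchange of $x$ and $y$ is an involution fixing $O$, so it is the map $P\mapsto-P$. Hence $2P_t=O$
if and only if $t=1$.

Fix $m\geq1$. By analyticity, the set of $t$ with $mP_t=O$ is either locally finite or all of
$(0,\infty)$. In the second case $2P_t$ would be a point of $m$-torsion tending to $O$ as $t\to1$.
This would force $2P_t=O$ for all $t$ near $1$, which is false. So
\[
\cE=\{t>0:\ mP_t=O\text{ for some }1\leq m\leq12\}
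\]
is locally finite. By Mazur's theorem \cite{Maz}, a rational torsion point of an elliptic curve over
$\Q$ has order at most $12$. Thus $P_t$ has infinite order if $t\in\Q\setminus\cE$.

The points with $x,y,z>0$ form an open and closed subset of $E(\R)$ which contains $P_t$ and not
$O$. Therefore $E(\R)\simeq\R/\Z\times\Z/2\Z$, and $P_t$ lies outside the identity component. A
point of infinite order in that component generates a dense subgroup of $E(\R)$.
\end{proof}

As in \cite{CKSTT}, we separate the combinatorics of $\Lambda$ from the choice of the frequencies.

\begin{definition}
A \emph{scheme} is a finite index set $I$ together with an ordered list of \emph{families}. Each
family has two \emph{parents} and $r$ \emph{children}, all distinct. An index is a child in at most
one family and a parent in at most one family. If it is both, the first of these families precedes
the second. Indices which are not children are called \emph{initial}.
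\end{definition}

Let $\be_i$ be the standard basis of $\Z^I$. To a family $G$ with parents $a,b$ and children
$c_1,\dots,c_r$ we attach the vector
\[
\bm_G=\be_a+\be_b-\be_{c_1}-\dots-\be_{c_r},
\]
and we call $\Gamma$ the lattice generated by these vectors. For $\ell\in\Z^I$ and $k\in\R^I$ we
write $|\ell|=\sum|\ell_i|$, $\ell\cdot k=\sum\ell_ik_i$ and $\ell\cdot k^3=\sum\ell_ik_i^3$. The
definition gives at once:
\begin{itemize}
\item[$(O)$] If $\ell=\sum n_G\bm_G\neq0$, the support of $\ell$ contains the parents of the first
family with $n_G\neq0$ and the children of the last one.
\end{itemize}
In particular $|\ell|\geq r+2=n$ for all nonzero $\ell\in\Gamma$. Our schemes will also satisfy:
\begin{itemize}
\item[$(S)$] The only vectors of $\Gamma$ with $|\ell|=n$ are the $\pm\bm_G$.
\end{itemize}

We now describe the ideal frequencies. The numbers
\[
\tc=\sqrt5-1,\qquad \td=\frac{3-\sqrt5}{2}
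\]
satisfy $(\tc,\td,\td)\in\cC_{1,1}$. So two equal frequencies $d$ can be split into $\tc d$, $\td d$,
$\td d$, and the last two can be split again.

\begin{definition}\label{def:standard}
A vector $k^*\in(0,\infty)^I$ is \emph{standard} if the following holds for every family, with
parents $a,b$. The ratio $k^*_a/k^*_b$ equals $1$ or lies outside $\cE$, and the children have
frequencies
\[
c,\quad \tc d,\ \tc\td d,\ \dots,\ \tc\td^{r-4}d,\quad \td^{r-3}d,\ \td^{r-3}d
\]
for some $c,d>0$ with $(c,d,d)\in\cC_{k^*_a,k^*_b}$. For $r=3$ this list is $c,d,d$.
\end{definition}

\begin{proposition}\label{prop:Lambda}
Every neighbourhood of a standard vector $k^*$ contains a vector $k\in\Q^I$, with distinct positive
entries, such that $\bm_G\cdot k=\bm_G\cdot k^3=0$ for all families $G$, and
\begin{equation}\label{generic}
|\ell|\leq n,\quad \ell\cdot k^3=(\ell\cdot k)^3\quad\Longrightarrow\quad
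\ell\in\Gamma\ \text{ or }\ \ell\in\Gamma\pm\be_i\text{ for some }i\in I .
\end{equation}
\end{proposition}

\begin{proof}
Distinctness follows from the other properties. Indeed, if $k_i=k_j$ with $i\neq j$, then
$\ell=\be_i-\be_j$ satisfies the hypothesis of \eqref{generic} and $\ell\cdot k=0$. Hence
$\ell\in\Gamma$, which contradicts $(O)$.

\smallskip\noindent\textbf{Families with three children.} We first treat schemes whose families have
three children, keeping the same $n$ in \eqref{generic}. We argue by induction on the number of
families. Put $P_\ell(k)=\ell\cdot k^3-(\ell\cdot k)^3$. If there is no family, $P_\ell$ is the zero
polynomial only for $\ell=0$ and $\ell=\pm\be_i$. It is enough to choose $k$ outside finitely many
hypersurfaces.

Now remove the last family $G$ and its children. Choose the remaining frequencies by the induction
hypothesis, very close to their ideal values. The parents $a,b$ of $G$ have distinct frequencies, so
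$k_a/k_b\notin\cE$ by local finiteness. By smoothness and Lemma \ref{lem:curve}, the curve
$\cC=\cC_{k_a,k_b}$ has infinitely many rational points near the ideal frequencies of the children.
Since $\cC$ is irreducible, each $P_\ell$ either vanishes identically on $\cC$ or has finitely many
zeros there. We choose a rational point which avoids all these finite sets for $|\ell|\leq n$.

It remains to prove \eqref{generic} when $P_\ell$ vanishes on $\cC$. We use $c,d,e$ both for the
three children and for their frequencies. On the plane $c+d+e=k_a+k_b$ the polynomial $P_\ell$ has
degree at most three, so it is a constant multiple of $c^3+d^3+e^3-k_a^3-k_b^3$. The operator
\[
(\partial_c-\partial_d)(\partial_d-\partial_e)(\partial_e-\partial_c)
\]
is tangent to this plane and annihilates $c^3,d^3,e^3$. Applying it, we find
\[
(\ell_c-\ell_d)(\ell_d-\ell_e)(\ell_e-\ell_c)=0 .
\]
Suppose for instance that $\ell_d=\ell_e$. Then $\ell+\ell_d\bm_G=\ell'+t\be_c$, where $t\in\Z$, the
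vector $\ell'$ is supported on the old indices, and $|\ell'|\leq|\ell|$. On $\cC$ we have
\[
tc^3+\ell'\cdot k^3-(tc+\ell'\cdot k)^3=0 .
\]
The coordinate $c$ takes infinitely many values on $\cC$, so this is an identity in $c$. Hence
$P_{\ell'}(k)=0$, and either $t=0$, or $t=\pm1$ and $\ell'\cdot k=0$. We apply the induction
hypothesis to $\ell'$. If $t=0$ we are done. If $t=\pm1$, then $\ell'\cdot k=0$ forces
$\ell'\in\Gamma$, and so $\ell\in\Gamma\pm\be_c$.

\smallskip\noindent\textbf{The general case.} Replace each family by $r-2$ consecutive families with
three children, following the splittings in Definition \ref{def:standard}. This adds $r-3$ pairs of
auxiliary indices per family. Each pair is born in one of the new families and forms the parents of
the next one. Apply the first part to this scheme, call $\Gamma'$ its lattice, and discard the
auxiliary frequencies.

Every vector of $\Gamma'$ has equal entries on the two indices of an auxiliary pair. Hence a vector
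supported on $I$ cannot lie in $\Gamma'\pm\be_i$ with $i$ auxiliary. Moreover, a vector of $\Gamma'$
is supported on $I$ only if the $r-2$ consecutive families have the same coefficient. Thus
$\Gamma'\cap\Z^I=\Gamma$, and \eqref{generic} follows.
\end{proof}

The conclusions of Proposition \ref{prop:Lambda} are invariant under dilation. After multiplying $k$
by a common denominator, we obtain the set
\[
\Lambda=\{k_i:\ i\in I\}\subset\N .
\]

\subsection{Normal form}\label{sec:NF}
Consider a scheme satisfying $(S)$ and any $k\in(0,\infty)^I$ with $\bm_G\cdot k=0$ for all $G$. Its
\emph{toy model} is the system
\begin{equation}\label{toy}
\dot w_i=-\ii k_i\frac{\partial \cH_I}{\partial\overline{w_i}},\quad i\in I,\qquad
\cH_I=h(y)+\sum_G2\,\mathrm{Re}\,\big(w_aw_b\,\overline{w_{c_1}}\cdots\overline{w_{c_r}}\big),
\end{equation}
where $y_i=|w_i|^2$ and $a,b,c_1,\dots,c_r$ are the members of $G$. Here $h=0$ if $n$ is odd, while
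for even $n$
\begin{equation}\label{h}
h(y)=\sum_{\alpha\in\Z_{\geq0}^I,\ |\alpha|=n/2}\ \prod_{i\in I}\frac{y_i^{\alpha_i}}{(\alpha_i!)^2}.
\end{equation}
The quantity $\sum y_i$ is conserved, so solutions are global. Note that $\cH_I$ does not depend on
$k$, and that \eqref{toy} makes sense even if the $k_i$ are irrational or repeated.

\begin{lemma}\label{lem:toy}
Assume $(S)$, and let $\Lambda$ be given by Proposition \ref{prop:Lambda}. Then the sequences
supported on $\pm\Lambda$ form an invariant subspace of \eqref{res}. On this subspace, with $w_i$
standing for $w_{k_i}$, system \eqref{res} is \eqref{toy}.
\end{lemma}

\begin{proof}
Suppose that $j_1,\dots,j_p\in\pm\Lambda$ appear in the sum \eqref{res}. Then $j=\ell\cdot k$ and
$j^3=\ell\cdot k^3$ for some $\ell$ with $|\ell|\leq p$. By \eqref{generic}, either
$j\in\pm\Lambda$ or $j=0$, and in the latter case the right side of \eqref{res} vanishes. This proves
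invariance.

Similarly, a monomial of \eqref{Hres} supported on $\pm\Lambda$ gives a vector $\ell$ with
$|\ell|\leq n$ and $\ell\cdot k=\ell\cdot k^3=0$. By \eqref{generic}, $\ell\in\Gamma$. So $\ell=0$ or
$\ell=\pm\bm_G$. In the first case the monomial is $\prod y_i^{\alpha_i}$, and it occurs
$n!/\prod(\alpha_i!)^2$ times. In the second case it has $n$ distinct factors and occurs $n!$ times.
\end{proof}

Next we remove the nonresonant terms generated by a given orbit. There are finitely many of them, as
in the weak normal form of \cite{GG,Giu}.

\begin{lemma}\label{lem:NF}
Let $w(\tau)$, $0\leq\tau\leq T_0$, be a solution of \eqref{res} supported on a finite set
$\pm\Lambda$, and put
\[
V(t,x)=\sum_{j\in\pm\Lambda}w_j(p!\,\e t)\,e^{\ii(jx+j^3t)},\qquad 0\leq t\leq T_\e:=\frac{T_0}{p!\,\e}.
\]
There is a smooth real function $U$ such that, on $[0,T_\e]\times\T$,
\[
|U-V|\lesssim\e,\qquad |U|+|\partial_xU|\lesssim1,\qquad
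|\partial_tU+\partial_x^3U+\e\,\partial_xF(U)|\lesssim\e(\e+A).
\]
The constants depend on $w$, $T_0$ and $f$, but not on $\e,A\in(0,1]$.
\end{lemma}

\begin{proof}
By \eqref{res} the resonant terms cancel, so that
\[
\partial_tV+\partial_x^3V+\e\kappa\,\partial_x(V^p)
=\e\sum_{j,\Omega}\gamma_{j,\Omega}(\tau)\,e^{\ii(jx+(j^3+\Omega)t)} .
\]
The sum is finite, the $\Omega$ are nonzero integers, and the $\gamma_{j,\Omega}$ are smooth. Define
\[
U=V-\e\sum_{j,\Omega}\frac{\gamma_{j,\Omega}(\tau)}{\ii\Omega}\,e^{\ii(jx+(j^3+\Omega)t)} .
\]
This function is real, and $\partial_tU+\partial_x^3U+\e\kappa\,\partial_x(V^p)=O(\e^2)$. Finally
$\partial_x(F(U)-\kappa V^p)=O(\e+A)$.
\end{proof}

\subsection{The toy model for even $p$}\label{sec:toy}
For a solution of \eqref{toy} we write $|w|_{k,s}^2=\sum_{i\in I}k_i^{2s}|w_i|^2$.

\begin{proposition}\label{prop:even}
Let $p$ be even, $s>0$, $s\neq1$ and $M>1$. There are a scheme satisfying $(S)$, a standard vector
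$k^*$, a solution $w$ of \eqref{toy} with $k=k^*$ and a time $T_0>0$ such that
\begin{equation}\label{toygrowth}
|w(T_0)|_{k^*,s}>M\,|w(0)|_{k^*,s}>0 .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{The scheme.} Let
\[
(\varrho_1,\dots,\varrho_r)=(\tc,\tc\td,\dots,\tc\td^{r-3},\td^{r-2},\td^{r-2}).
\]
Then $\sum\varrho_l=\sum\varrho_l^3=2$. Fix $N\geq1$. The indices are the pairs $(\alpha,\sigma)$,
where $\alpha$ is a word of length $|\alpha|\leq N$ in the letters $1,\dots,r$, and
$\sigma\in\{0,1\}^{N-|\alpha|}$. For $|\alpha|<N$ and $\sigma\in\{0,1\}^{N-|\alpha|-1}$ we form the
family with parents $(\alpha,\sigma0)$, $(\alpha,\sigma1)$ and children $(\alpha l,\sigma)$,
$l=1,\dots,r$. We call $\alpha$ the word of this family, and list the families by increasing
$|\alpha|$. We give $(\alpha,\sigma)$ the frequency
\[
k_\alpha=\varrho_{\alpha_1}\cdots\varrho_{\alpha_{|\alpha|}} ,
\]
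with $k_\emptyset=1$. This defines a standard vector $k^*$.

To check $(S)$, let $\ell=\sum n_G\bm_G$ with $|\ell|=n$, and suppose that at least two families
occur. By $(O)$, the support of $\ell$ consists exactly of the parents of the first family and the
children of the last. So all the children of the first family, whose word we call $\alpha$, are
cancelled. Hence, for $l=1,2$, the sum contains a family whose word begins with $\alpha l$. Choose
one with the longest word. Its $r$ children are not cancelled. This gives $|\ell|\geq2r+2>n$, a
contradiction.

\smallskip\noindent\textbf{Reduction to a monotone system.} Since $n$ is odd, $h=0$. We look for
solutions of the form
\[
w_{(\alpha,\sigma)}=\sqrt{k_\alpha}\,a_\alpha\,e^{\ii\vartheta},\qquad a_\alpha\in\R,\qquad
(r-2)\vartheta=-\pi/2 .
\]
Let $\alpha^-$ be $\alpha$ without its last letter, and let $g_\alpha=k_\alpha\prod_l\sqrt{k_{\alpha l}}$.
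System \eqref{toy} becomes
\begin{equation}\label{real}
\dot a_\alpha=g_{\alpha^-}\,a_{\alpha^-}^2\prod_{l:\ \alpha^-l\neq\alpha}a_{\alpha^-l}
\;-\;g_\alpha\,a_\alpha\prod_{l=1}^ra_{\alpha l}.
\end{equation}
The first term is absent for $\alpha=\emptyset$, and the second for $|\alpha|=N$. Because the two
parents coincide, the loss term is proportional to $a_\alpha$. So nonnegative data stay nonnegative,
as in dyadic models of fluids \cite{KP}.

We take $a_\emptyset(0)=1$, and $a_\alpha(0)^2=\delta_{|\alpha|}$, $a_\alpha(0)\geq0$ for
$|\alpha|\geq1$. Define
\[
X_\alpha(\tau)=\int_0^\tau2g_\alpha a_\alpha^2\prod_{l}a_{\alpha l}\,d\tau'\quad(|\alpha|<N),
\qquad X_\alpha=0\quad(|\alpha|=N).
\]
These functions are nondecreasing. With the conventions $\delta_0=0$ and $X_{\emptyset^-}=1$, we have
\begin{equation}\label{balance}
a_\alpha^2=\delta_{|\alpha|}+X_{\alpha^-}-X_\alpha .
\end{equation}

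\smallskip\noindent\textbf{Complete transfer.} Fix $\eta\in(0,1)$. We claim that for $0\leq j\leq N$
there are $\delta_1,\dots,\delta_j\in(0,\eta)$ and $\tau_j\geq0$ such that the solution with
$\delta_{j+1}=\dots=\delta_N=0$ satisfies
\begin{equation}\label{claim}
X_\alpha(\tau_j)>1-\eta\qquad\text{for all }|\alpha|<j .
\end{equation}
There is nothing to prove for $j=0$. Assume the claim for some $j<N$. By continuous dependence,
\eqref{claim} remains true when $\delta_{j+1}$ is positive and small. Fix such a value in $(0,\eta)$.
The amplitudes with $|\alpha|\geq j+2$ vanish for all time, since each term of their equations
contains one of them. Therefore $X_\alpha=0$ for $|\alpha|=j+1$.

Now let $|\alpha|=j$. By \eqref{balance}, $a_{\alpha l}^2\geq\delta_{j+1}$ for every $l$. Hence there
is $c>0$ such that, for $\tau\geq\tau_j$,
\[
\dot X_\alpha\geq c\,a_\alpha^2\geq c\,\big(X_{\alpha^-}(\tau_j)-X_\alpha\big).
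\]
It follows that $\lim_{\tau\to\infty}X_\alpha\geq X_{\alpha^-}(\tau_j)>1-\eta$. The inequalities for
shorter words persist by monotonicity. So the claim holds for $j+1$, with $\tau_{j+1}$ large.

Take $j=N$ and $T_0=\tau_N$. By \eqref{balance} we also have $X_\alpha\leq1+N\eta$. Thus, as
$\eta\to0$ with $N$ fixed, $a_\alpha(T_0)^2$ tends to $1$ for $|\alpha|=N$ and to $0$ otherwise.
Since $|w|_{k^*,s}^2=\sum_\alpha2^{N-|\alpha|}k_\alpha^{2s+1}a_\alpha^2$, we obtain
\[
\frac{|w(T_0)|_{k^*,s}^2}{|w(0)|_{k^*,s}^2}\longrightarrow\rho(s)^N,\qquad
\rho(s)=\frac12\sum_{l=1}^r\varrho_l^{2s+1}.
\]
The function $\rho$ is strictly convex, and $\rho(0)=\rho(1)=1$. If $s>1$, then $\rho(s)>1$, and
\eqref{toygrowth} holds for $N$ large and $\eta$ small. If $0<s<1$, then $\rho(s)<1$, and we use the
solution $\overline{w(T_0-\tau)}$ instead.
\end{proof}

\subsection{Approximation argument}\label{sec:approx}
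The loss of derivative is handled by the relative entropy identity for conservation laws \cite{Daf}.
In it, only the approximate solution is differentiated.

\begin{proposition}\label{prop:approx}
Let $w$, $V$, $T_\e$ be as in Lemma \ref{lem:NF}. If $\e$ is small enough, the solution $v$ of
\eqref{scaled} with $v(0)=V(0)$ is smooth and global, and
\[
\sup_{t\in\R}\|v(t)\|_1\lesssim1,\qquad \sup_{0\leq t\leq T_\e}\|v(t)-V(t)\|_{L^2}\lesssim\e+A .
\]
The constants depend only on $w$, $T_0$ and $f$.
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the primitive of $F$ vanishing at zero. The quantities $\int v^2$ and
$\int(\frac12v_x^2-\e\mathcal F(v))$ are conserved. As long as $\|v(t)\|_1\leq\|v(0)\|_1+1$, they give
$\|v(t)\|_1^2=\|v(0)\|_1^2+O(\e)$. For small $\e$, a continuity argument yields the $H^1$ bound and
global existence. In particular $v$ is bounded.

Let $U$ be given by Lemma \ref{lem:NF}, let $R$ be its residual in \eqref{scaled}, and put $\xi=v-U$.
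Then
\[
\frac12\frac{d}{dt}\int\xi^2=\e\int\xi_x\big(F(v)-F(U)\big)-\int\xi R .
\]
We have
\[
\partial_x\int_0^{\xi}\big(F(U+\zeta)-F(U)\big)d\zeta
=\xi_x\big(F(v)-F(U)\big)+U_x\big(F(v)-F(U)-F'(U)\xi\big).
\]
The last term is $O(\xi^2)$, because $v$, $U$ and $U_x$ are bounded. Therefore
\[
\frac{d}{dt}\|\xi\|_{L^2}^2\lesssim\e\|\xi\|_{L^2}^2+\e(\e+A)\|\xi\|_{L^2} .
\]
Since $\|\xi(0)\|_{L^2}\lesssim\e$ and $\e T_\e=T_0/p!$, Gronwall's lemma gives
$\|\xi\|_{L^2}\lesssim\e+A$ on $[0,T_\e]$.
\end{proof}

\subsection{Growth of Sobolev norms for gKdV solutions}\label{sec:growth}
The next lemma applies to both parities of $p$.

\begin{lemma}\label{lem:growth}
Let $s>0$. Suppose that for every $M>1$ there are a scheme satisfying $(S)$, a standard vector $k^*$
and a solution of \eqref{toy} satisfying \eqref{toygrowth}. Then all the conclusions of Theorem
\ref{thm:even} hold for this $s$.
\end{lemma}

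\begin{proof}
Take $M>\max\{1,2\cK/\mu\}$. Solutions of \eqref{toy} depend continuously on $k$. So, with the same
initial datum and the same $T_0$, inequality \eqref{toygrowth} holds for a rational vector $k$ given
by Proposition \ref{prop:Lambda}. Multiplying $k$ by a common denominator only rescales time, and it
does not change the ratio of the norms. By Lemma \ref{lem:toy} we obtain a solution $w$ of
\eqref{res}, supported on $\pm\Lambda$, and a new time $T_0$ such that
\[
\|w(T_0)\|_s>M\|w(0)\|_s>0 .
\]
From now on $w$ is fixed, and the only parameter is the dilation factor $q$. Set
\[
A=\frac{\mu}{q^s\|w(0)\|_s},\qquad \e=A^{p-1}q^{-2}.
\]
Both tend to zero as $q\to\infty$. Let $v$ be given by Proposition \ref{prop:approx}, and let
$u(t,x)=Av(q^3t,qx)$. It has zero mean, and $\|u(0)\|_s=\mu$ by \eqref{normscale}. Keeping only the
Fourier modes in $\pm\Lambda$, we get, for large $q$,
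\[
\|v(T_\e)\|_s\geq\|w(T_0)\|_s-O(\e+A)\geq\frac M2\|w(0)\|_s .
\]
Hence $\|u(T)\|_s\geq M\mu/2\geq\cK$ at the time
\[
T=\frac{T_\e}{q^3}=\frac{T_0}{p!\,qA^{p-1}}=C\,q^{(p-1)s-1},
\]
where $C$ does not depend on $q$. If $s<1/(p-1)$, this tends to zero as $q\to\infty$. Finally, for
all $t$ we have $\|u(t)\|_{L^\infty}\lesssim A\to0$ and $\|u(t)\|_1\lesssim Aq\lesssim q^{1-s}$. The
last bound tends to zero if $s>1$.
\end{proof}

\noindent\textbf{Conclusion of the proof of Theorem \ref{thm:even}.} Combine Proposition
\ref{prop:even} and Lemma \ref{lem:growth}. \qed

\subsection{Proof of Theorem \ref{thm:odd}}\label{sec:odd}
Let $p\geq5$ be odd, $m=n/2\geq3$ and $s\geq2p+12$. By Lemma \ref{lem:growth}, it suffices to
construct solutions of \eqref{toy} which satisfy \eqref{toygrowth} with $M$ arbitrarily large.

We let a weak wave, the \emph{probe}, climb a ladder of frequencies. It is driven by strong waves of
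much lower frequency, the \emph{pumps}, which are small in $H^s$ and barely change. They play the
role of the time-dependent potential in linear examples of growth, such as \cite{Cha}. Below, $L$ is
a large parameter, and constants depend only on $p$ and $s$.

\smallskip\noindent\textbf{The scheme.} Choose $\theta\in[L^{-2},2L^{-2}]$ with $1/\theta\notin\cE$.
By the intermediate value theorem there is $\gamma\in[\theta^3/8,\theta^3/2]$ such that
\[
(1+\gamma)^3+\tfrac14(\theta-\gamma)^3=1+\theta^3 .
\]
Put $\lambda=1+\gamma$ and $d=(\theta-\gamma)/2$, so that $(\lambda,d,d)\in\cC_{1,\theta}$. Definition
\ref{def:standard} gives a family whose parents have frequencies $1,\theta$ and whose children have
frequencies $\lambda,\beta_1,\dots,\beta_{r-1}$, with $\beta_l>0$ and $\sum\beta_l=\theta-\gamma$.

Let $N$ be the least integer with $\lambda^N\geq L$. Then $L^5\leq N\leq L^7$ and $\lambda^N\leq2L$.
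For $0\leq j<N$, the $j$-th family has parents $a_j,b_j$ and children
$a_{j+1},d_{j,1},\dots,d_{j,r-1}$. We take the standard frequencies
\[
k_{a_j}=\lambda^j,\qquad k_{b_j}=\theta\lambda^j,\qquad k_{d_{j,l}}=\beta_l\lambda^j .
\]
The $a_j$ are the modes of the probe. The $b_j$ and $d_{j,l}$ are the pumps, and their frequencies
are at most $2/L$. The indices $d_{j,l}$ are never parents, so they cannot cancel in a vector of
$\Gamma$. Together with $(O)$, this gives $(S)$.

\smallskip\noindent\textbf{Tuning the pumps.} For $t\in[\frac12,1]$ define $y^*$ by
\[
y^*_{a_j}=0,\qquad y^*_{b_j}=t,\qquad y^*_{d_{j,l}}=1 .
\]
Let $B(z)=\sum_{\nu\geq0}z^\nu/(\nu!)^2$, and define $h_\nu$ and $\beta'_\nu$ by the power series
\[
\prod_{i\in I}B(zy_i^*)=\sum_\nu h_\nu z^\nu,\qquad
\frac{B'(z)}{B(z)}=\sum_\nu\beta'_\nu z^\nu=1-\frac z2+\dots
\]
For $\nu\leq m$, the number $h_\nu$ is comparable to $N^\nu$. By \eqref{h}, $h(y)$ is the coefficient
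of $z^m$ in $\prod B(zy_i)$. Hence
\[
\partial_ih(y^*)=\Phi(y_i^*),\qquad \Phi(Y):=\sum_{\nu=0}^{m-1}\beta'_\nu\,h_{m-1-\nu}\,Y^\nu ,
\]
and, uniformly in $t$ and in $Y\in[0,1]$,
\[
\Psi(Y):=\Phi(0)-\Phi(Y)=\tfrac12Yh_{m-2}\big(1+O(N^{-1})\big).
\]
The expression $\theta\Psi(t)-(\theta-\gamma)\Psi(1)$ is continuous in $t$. It is positive at $t=1$
and negative at $t=\frac12$. We fix a zero $t$, which means that
\begin{equation}\label{tuned}
\theta\,\Phi(t)-(\theta-\gamma)\,\Phi(1)=\gamma\,\Phi(0).
\end{equation}

System \eqref{toy} has the exact solution $w_i^*(\tau)=e^{-\ii\tau k_i\Phi(y^*_i)}w^*_i(0)$, with
$w^*_{a_j}(0)=0$, $w^*_{b_j}(0)=\ii\sqrt t$ and $w^*_{d_{j,l}}(0)=1$. By \eqref{tuned},
\[
w^*_{b_j}\prod_l\overline{w^*_{d_{j,l}}}=\ii\sqrt t\;e^{-\ii\tau(\lambda^{j+1}-\lambda^j)\Phi(0)} .
\]
So, in the variables $z_j=\lambda^{-j/2}e^{\ii\tau\lambda^j\Phi(0)}w_{a_j}$, the equations of the probe
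linearized at $w^*$ are
\begin{equation}\label{chain}
\dot z_j=G_{j-1}z_{j-1}-G_jz_{j+1},\qquad 0\leq j\leq N .
\end{equation}
Here $G_{-1}=G_N=0$, and $G_j=g\lambda^j$ for $0\leq j<N$, with $g=\sqrt{t\lambda}\in[\frac12,2]$. The
flow of \eqref{chain} is unitary in $\ell^2$.

\smallskip\noindent\textbf{The linear chain.} Let $z$ be the real solution of \eqref{chain} with
$z_0(0)=z_1(0)=2^{-1/2}$ and $z_j(0)=0$ for $j\geq2$. Put $T_*=9/\gamma\lesssim L^6$. We claim that
\begin{equation}\label{arrival}
z_N(T_0)^2\gtrsim L^{-7}\qquad\text{for some }T_0\in(0,T_*] .
\end{equation}
We use a positive commutator argument (compare \cite{MM,LMMT}). Let
\[
W=\sum_{j=0}^N\lambda^{-j}z_j^2\in[0,1],\qquad J=\sum_{j=0}^{N-1}z_jz_{j+1},\qquad J(0)=\frac12 .
\]
Then $\dot W=-2g\gamma\lambda^{-1}J$ and
\[
\dot J=\sum_{j=0}^N(G_j-G_{j-1})z_j^2-\sum_{j=0}^{N-2}(G_{j+1}-G_j)z_jz_{j+2} .
\]
Put $\Delta_j=g\gamma\lambda^{j-1}$. The first sum is at least
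$\sum_{j=0}^N\Delta_jz_j^2-g\lambda^Nz_N^2$. In the second sum
$G_{j+1}-G_j=\sqrt{\Delta_j\Delta_{j+2}}$, so this sum is at most $\sum_{j=0}^N\Delta_jz_j^2$. Hence
\[
\dot J\geq-g\lambda^Nz_N^2\geq-4Lz_N^2 .
\]
If $J\geq\frac14$ on $[0,T_*]$, then $W(0)-W(T_*)\geq\gamma T_*/8>1$, which is impossible. So $J$
falls below $\frac14$, and $4L\int_0^{T_*}z_N^2\,d\tau\geq\frac14$. This proves \eqref{arrival}.

\smallskip\noindent\textbf{The nonlinear system.} Let $\delta^2=L^{-7m-15}$. Let $w$ be the solution of
\eqref{toy} with $w_{a_j}(0)=\delta\lambda^{j/2}z_j(0)$ and with $w_i(0)=w_i^*(0)$ for the pumps. Each
interaction monomial contains one probe mode and the conjugate of another. So
$\sum_j\lambda^{-j}|w_{a_j}|^2=\delta^2$ is conserved, and $\sum_jy_{a_j}\leq2L\delta^2$.

As long as all pumps have modulus at most $2$, each of them satisfies
\[
\dot w_i=-\ii k_i\,\partial_ih(y)\,w_i+O(\delta^2),
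\]
because $k_i\leq2/L$ and the interaction term contains two probe modes. Thus
$|y_i-y_i^*|\lesssim L^6\delta^2$ on $[0,T_*]$, and the bound by $2$ holds on the whole interval.
Summing over all modes gives $\sum_{i\in I}|y_i-y_i^*|\lesssim L^{13}\delta^2$. By \eqref{h}, the second
derivatives of $h$ are $O(N^{m-2})$ on the segment from $y^*$ to $y$. Therefore
\[
|\partial_ih(y)-\Phi(y_i^*)|\lesssim L^{7m-1}\delta^2\qquad\text{for all }i\in I .
\]
Inserting this in the equation of the pumps, we get $|w_i-w_i^*|\lesssim L^{7m+4}\delta^2$ for each
pump, on $[0,T_*]$.

Now let $Z_j=\delta^{-1}\lambda^{-j/2}e^{\ii\tau\lambda^j\Phi(0)}w_{a_j}$, so that $\|Z\|_{\ell^2}=1$ and
$Z(0)=z(0)$. By the last two estimates, $Z$ solves \eqref{chain} with its matrix perturbed by a
tridiagonal matrix whose entries are $O(L^{7m+5}\delta^2)$. Duhamel's formula and unitarity give
\[
\sup_{[0,T_*]}\|Z-z\|_{\ell^2}\lesssim L^{7m+11}\delta^2=L^{-4}.
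\]
With \eqref{arrival}, this yields $|Z_N(T_0)|^2\gtrsim L^{-7}$. Hence
\[
|w(T_0)|_{k,s}^2\geq\lambda^{N(2s+1)}\delta^2|Z_N(T_0)|^2\gtrsim L^{2s-6}\delta^2 .
\]
At time zero there are $rN$ pumps, of modulus at most $1$ and frequency at most $2/L$, so
\[
|w(0)|_{k,s}^2\lesssim\delta^2+L^{7-2s}\lesssim\delta^2 .
\]
In the last step we used $2s\geq4p+24\geq7m+22$. The ratio of the two norms is therefore at least a
constant times $L^{s-3}$. Taking $L$ large gives \eqref{toygrowth}, and Lemma \ref{lem:growth}
completes the proof. \qed

\end{document}
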